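# Resurgence of the Nekrasov partition function: Voros operators and the quantum dilogarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the genus expansion of the Nekrasov partition function of pure $SU(2)$ gauge theory is resurgent, for every ratio $\epsilon_2/\epsilon_1\in\mathbb C^*$ and at every smooth point of the Coulomb branch. Its Stokes automorphisms are products of quantum dilogarithms, and the Stokes constants are the refined BPS indices. This is the conjecture of Alexandrov, Mariño and Pioline for the Seiberg–Witten curve, whose BPS structure is coupled. The proof identifies finite differences of the partition function with operator-valued Voros symbols.

## 1. Introduction

Iwaki and Kidwai [IK] related the partition functions of spectral curves of hypergeometric type to BPS structures by means of *paths joining poles*. The Voros symbol of such a path is a finite difference of the partition function [IKT]. Its jumps are BPS automorphisms, so the BPS indices control the partition function itself.

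Their curves have genus zero, their BPS structures are uncoupled, and their partition functions are unrefined. In this paper we carry the idea to a case where none of these properties holds.

### 1.1. The Nekrasov partition function

Put $\epsilon_1=\hbar$ and $\epsilon_2=\kappa\hbar$, with $\kappa\in\mathbb C^*$ fixed. The partition function of pure $SU(2)$ theory has an expansion
$$\mathcal Z=\exp\Big(\frac{F_0}{\epsilon_1\epsilon_2}+F_1\Big)f,\qquad f=\exp\sum_{g\ge2}\hbar^{2g-2}F_g. \tag{1.1}$$
Its leading term is determined by the periods $Z_\gamma$ of the Seiberg–Witten curve [NY, NO]. We study the Borel transform $\hat f(\zeta)$, where $\hat\varphi=\sum_{k\ge1}\varphi_k\zeta^{k-1}/(k-1)!$ for a series $\varphi=\sum\varphi_k\hbar^k$.

### 1.2. The conjecture and earlier work

Gu–Mariño [GM] and Iwaki–Mariño [IM] proposed a formula for the Stokes automorphisms of the topological string. Alexandrov, Mariño and Pioline [AMP] extended it to the refined case. For our curve, their conjecture predicts singularities at the multiples of $Z_\gamma$ and $Z_\gamma/\kappa$, where $\gamma$ is a BPS class. It also predicts that the jumps are quantum dilogarithms of shift operators, weighted by refined BPS indices. See [DK, Gu] for recent work on these proposals.

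Refined statements of this kind are known in uncoupled examples, where the partition function reduces to Barnes functions [BBS, KO]; see also [FO] on the resurgence of refined free energies. For the Seiberg–Witten curve one can appeal to Painlevé equations when $\kappa=-1$, and to the Mathieu equation when $\kappa\to0$ [GGM]. Neither tool is available for general $\kappa$. To our knowledge, the refined conjecture has not been proved for any coupled BPS structure.

### 1.3. Results

To each path $\beta$ between the two poles we attach a *Voros operator* $\widehat W_\beta$, which acts on functions of the instanton parameter. Periods are quantized to operators $\hat Z_\gamma$ in the Coulomb parameter, and we put $X_\gamma=e^{-\hat Z_\gamma/\epsilon_1}$.

**Theorem 1.1** (Theorem 3.2). *For every simple such path, with associated cycle $\delta$, we have $\widehat W_\beta\mathcal Z=X_{-\delta/2}\mathcal Z$.*

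Call the rays through $Z_\gamma$ and $Z_\gamma/\kappa$, for BPS classes $\gamma$, the *BPS rays*. For a sector $\Delta$, let $\mathbb S(\Delta)$ be the product of quantum dilogarithms defined in §2.4.

**Theorem 1.2.** *The following hold for every $\kappa\in\mathbb C^*$, at every point of the universal cover of the smooth Coulomb branch.*

1. *The series $\hat f$ converges near $0$ and continues holomorphically along every non-BPS ray.*
2. *If $\Delta$ is bounded by non-BPS directions $\vartheta_-<\vartheta_+<\vartheta_-+\pi$, then*
$$\mathcal S_{\vartheta_+}\mathcal Z\approx\mathbb S(\Delta)\,\mathcal S_{\vartheta_-}\mathcal Z. \tag{1.2}$$
3. *The function $\hat f$ is endlessly continuable, with singularities among the points $Z_\gamma+Z_{\gamma'}/\kappa$, where $\gamma,\gamma'$ lie in the charge lattice. The singular parts are given by (5.5).*

Here $\mathcal S_\vartheta$ is the Laplace transform with a cutoff $L$. It replaces $f$ in (1.1) by
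$$1+\int_0^{Le^{i\vartheta}}e^{-\zeta/\hbar}\hat f\,d\zeta.$$
In $\mathbb S(\Delta)$ we keep the terms of size $e^{-\omega/\hbar}$ with $|\omega|\le L$.

The sign $\approx$ means equality *to all exponential orders*. For each $N$, once $L$ is large, the difference is $e^{F_0/\epsilon_1\epsilon_2}O(e^{-N/|\hbar|})$. The bound is uniform near the given point, as $\hbar\to0$ along a fixed ray making acute angles with $\vartheta_\pm$. We use the same sign when the factor $e^{F_0/\epsilon_1\epsilon_2}$ has been removed.

| Uncoupled case [IK] | This paper |
|---|---|
| quantum curve | non-stationary Mathieu equation |
| path Voros symbol | Voros operator |
| difference equation of step $\hbar$ | two systems, of steps $\epsilon_1/2$ and $\epsilon_2/2$ |
| BPS automorphism | conjugation by a quantum dilogarithm |

### 1.4. Remarks

1. We do not claim Borel summability. For irrational $\kappa>0$, some residues of $\hat f$ grow faster than exponentially (Remark 5.5). This is why (1.2) is stated with cutoffs. We also do not treat the five-dimensional theories of [AMP].

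2. Several ingredients come from elsewhere.
   - Monodromies of degenerate fields act on conformal blocks by difference operators [AGGTV, DGOT, TV]. Lemma 3.1 is a WKB form of the connection formulas of [BILT].
   - Combining the equations for $\epsilon_1$ and $\epsilon_2$ is Teschner's idea [Te].
   - Relation (5.2) is the quantum $Q$-system [DFK]. It deforms Zamolodchikov's Wronskian relation [Za].
   - The Borel-plane integral equation in §4 adapts [DLS].

### 1.5. Organization

In §2 we recall the partition function and its BPS structure. In §3 we derive the difference equations. In §4 we turn them into a Volterra equation and continue $\hat f$. In §5 we compute the jumps and finish the proof.

## 2. Review of the partition function and its BPS structure

### 2.1. The spectral curve

Put $\Lambda=e^{t/4}$ and consider
$$y^2=u+2\Lambda^2\cosh x,\qquad x\in\mathbb C/2\pi i\mathbb Z.$$
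Let $M$ be the universal cover of $\{(u,t):u^2\ne4e^t\}$, based in the region where $u>0$ and $\Lambda>0$ is small. The compactified curve $\Sigma$ is a torus with involution $\iota:y\mapsto-y$. The fixed points of $\iota$ are two turning points and the points $p_\pm$ over $\operatorname{Re}x=\pm\infty$. Write $Z_\gamma=\oint_\gamma y\,dx$.

An *arc* is a lift $\beta$ to $\Sigma$ of a simple curve that joins the ends of the cylinder and avoids the turning points. We orient it from $p_-$ to $p_+$ and put $\delta(\beta)=\beta-\iota\beta$.

In the base region, let $\beta_0$ be the real line on the sheet $y>0$. Let $\gamma_B=\delta(\beta_0)$, and let $\gamma_A$ be the upward circle $\operatorname{Re}x=0$ on that sheet. Then $\langle\gamma_B,\gamma_A\rangle=1$. The charge lattice is $\Gamma=\mathbb Z\gamma_B+2\mathbb Z\gamma_A$.

Put $a=Z_{\gamma_A}/2\pi i$. Since $\partial_ua\neq0$, the pair $z=(a,t)$ is a local coordinate on $M$. Continuation along $t\to t+2\pi i$, combined with the symmetry $(x,t)\mapsto(x-\pi i,t+2\pi i)$, turns $\beta_0$ into a disjoint arc $\beta_1$ with $\delta(\beta_1)=\gamma_B-2\gamma_A$.

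### 2.2. The partition function

Put $\epsilon_+=\epsilon_1+\epsilon_2$. Let $V(a)$ be the Virasoro Verma module with central charge $1+6\epsilon_+^2/\epsilon_1\epsilon_2$ and highest weight $(\epsilon_+^2/4-a^2)/\epsilon_1\epsilon_2$. Let $v_0$ be its highest weight vector, and define $v_n$ at level $n$ by $L_1v_n=v_{n-1}$ and $L_2v_n=0$. By [HJS], Nekrasov's instanton series is
$$\mathcal Z_{\rm inst}(a)=\sum_{n\ge0}(\Lambda^2/\epsilon_1\epsilon_2)^{2n}\langle v_n,v_n\rangle.$$

Let $\Gamma_1(x)$ be the Stirling series of $\epsilon_1^{x/\epsilon_1-1/2}\Gamma(x/\epsilon_1)/\sqrt{2\pi}$. Let $\Gamma_2(x)$ be the Stirling series of Barnes' double gamma function, so that $\Gamma_2(x)=\Gamma_1(x)\Gamma_2(x+\epsilon_2)$. Set
$$\mathcal Z^\circ(a)=e^{-a^2t/\epsilon_1\epsilon_2}\mathcal Z_{\rm inst}(a),\qquad \mathcal Z(a)=\frac{\mathcal Z^\circ(a)}{\Gamma_2(2a)\Gamma_2(2a+\epsilon_+)}.$$

By [NY], every coefficient of $\epsilon_1\epsilon_2\log\mathcal Z_{\rm inst}$ is regular at $\epsilon_1=\epsilon_2=0$. Moreover, $F_0$ converges for small $\Lambda$ and satisfies $dF_0=Z_{\gamma_B}da-u\,dt$.

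The series $\mathcal Z$ is symmetric in $\epsilon_1,\epsilon_2$ and even in $\hbar$. Hence it has the form (1.1), with each $F_g$ a Laurent polynomial in $\kappa$. Rescaling $(a,\Lambda,\hbar)$ preserves $F_0/\epsilon_1\epsilon_2$ and $f$, and adds a constant to $F_1$.

### 2.3. The BPS spectrum

A trajectory of phase $\vartheta$ is a curve along which $e^{-i\vartheta}y\,dx$ is real. We orient its lifts so that this form is positive. The following is the Kronecker case of [BS, §§3–5, 10, 12].

**Proposition 2.1.** *Suppose there is no saddle connection of phase $\vartheta$.*

1. *The trajectories fill two half-planes and two strips. A generic trajectory from each strip gives a triangulation of the annulus, with one turning point in each triangle.*
2. *Let $\gamma_1,\gamma_2$ be the classes of the saddle connections crossing the strips, with $\vartheta<\arg Z_{\gamma_i}<\vartheta+\pi$ and $\langle\gamma_1,\gamma_2\rangle=2$. Their periods can be moved freely in this half-plane without changing the triangulation.*
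3. *If $\arg Z_{\gamma_2}\le\arg Z_{\gamma_1}$, these are the only BPS classes in the half-plane. Otherwise there are saddle connections with distinct endpoints in the classes $\gamma_i+n(\gamma_1+\gamma_2)$, $n\ge0$, and one ring domain of class $\gamma_1+\gamma_2$.*
4. *When $\vartheta$ crosses the phase of a single saddle connection, the edge of the triangulation meeting it is flipped.*

The cycles $\delta(\beta)$ of the two strips lie in $\Gamma$ and have intersection number $\pm2$. They therefore form a basis of $\Gamma$.

### 2.4. Quantum BPS automorphisms

Define $\hat Z_\gamma$ linearly in $\gamma$ by $\hat Z_{\gamma_A}=2\pi ia$ and $\hat Z_{\gamma_B}=\epsilon_1\epsilon_2\partial_a$. With $q=e^{\pi i\kappa}$, the operators $X_\gamma=e^{-\hat Z_\gamma/\epsilon_1}$ satisfy
$$X_\gamma X_{\gamma'}=q^{\langle\gamma,\gamma'\rangle}X_{\gamma+\gamma'}.$$
Taylor expansion of $F_0$ gives
$$X_\gamma\big(e^{F_0/\epsilon_1\epsilon_2}\varphi\big)=e^{F_0/\epsilon_1\epsilon_2-Z_\gamma/\epsilon_1}\,m_\gamma(z,\hbar)\,\varphi\big(a-\langle\gamma,\gamma_A\rangle\epsilon_2,t\big). \tag{2.1}$$
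Here $m_\gamma$ is holomorphic, and $m_\gamma(z,0)=\exp\big(\tfrac\kappa2\langle\gamma,\gamma_A\rangle\partial_aZ_\gamma\big)$.

The quantum dilogarithm
$$E(X)=\exp\sum_{k\ge1}\frac{(-1)^{k-1}X^k}{k(q^k-q^{-k})}$$
satisfies $E(q^2X)=(1+qX)E(X)$. Put
$$U_\gamma=\begin{cases}E(X_\gamma)&\text{for a saddle connection with distinct endpoints,}\\ E(-qX_\gamma)^{-1}E(-q^{-1}X_\gamma)^{-1}&\text{for the ring domain.}\end{cases}$$
These correspond to the refined indices $1$ and $-(q+q^{-1})$. For $\langle\gamma_1,\gamma_2\rangle=2$, the wall-crossing identity [KS, Ke] is
$$U_{\gamma_1}U_{\gamma_2}=U_{\gamma_2}U_{\gamma_1+2\gamma_2}\cdots U_{\gamma_1+\gamma_2}\cdots U_{2\gamma_1+\gamma_2}U_{\gamma_1}. \tag{2.2}$$

Let $U(\Delta)$ be the product of the $U_\gamma$ with $Z_\gamma\in\Delta$, with phases increasing from right to left. If $Z_{\gamma_1}$ and $Z_{\gamma_2}$ have the same phase, we use the order $U_{\gamma_1}U_{\gamma_2}$.

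A tilde denotes the exchange of $\epsilon_1$ and $\epsilon_2$. Thus $\widetilde U(\Delta)$ involves the classes with $Z_\gamma/\kappa\in\Delta$. Define
$$\mathbb S(\Delta)=U(\Delta)\widetilde U(\Delta).$$
The pairing on $\Gamma$ is even. Hence $\widetilde X_\gamma$ commutes with $X_{\gamma'/2}$, and $X_\gamma$ commutes with $\widetilde X_{\gamma'/2}$, for $\gamma,\gamma'\in\Gamma$. We call $Z_\gamma+Z_{\gamma'}/\kappa$ the *exponent* of the monomial $X_\gamma\widetilde X_{\gamma'}$.

At rational $\kappa$, the pole of the $k$th term of $\log U_\gamma$ cancels that of the $|k\kappa|$th term of $\log\widetilde U_{\pm\gamma}$, where $\pm$ is the sign of $\kappa$. This is the cancellation in Faddeev's dilogarithm. At such $\kappa$ we define $\mathbb S(\Delta)$ as the limit.

## 3. Voros operators and difference equations

### 3.1. Definition of the Voros operators

The quantum curve is replaced by
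$$\epsilon_1^2\psi_{xx}+\epsilon_1\epsilon_2\psi_t=2\Lambda^2\cosh x\;\psi. \tag{3.1}$$
Put $\xi_1=\Lambda^2e^x$, $\xi_2=\Lambda^2e^{-x}$ and $\mu=-(1+\kappa)/2$. Near $p_+$ let $r=\sqrt{\xi_1}$, and near $p_-$ let $r=\sqrt{\xi_2}$, choosing the branches with $y/r\to1$.

Let $w=\int y\,dx$, normalized by $w-2r\to0$ at $p_+$. Let $\chi$ solve
$$2y\chi_x+(y_x+\kappa w_t)\chi=0,\qquad \chi\sim e^{\kappa t/16}y^\mu\ \text{ at }p_+.$$
Derivatives in $t$ are taken at fixed $a$. The function $y^{-\mu}\chi$ is locally holomorphic and nonzero at both $p_\pm$.

Substitute $\psi=e^{F_0/\epsilon_1\epsilon_2-w/\epsilon_1}\chi g$ and use $(w,t)$ as coordinates. The equation for $\chi$ cancels the extra terms in $g_w$, and (3.1) becomes
$$(2-\hbar\partial_w)g_w=\hbar Dg,\qquad D=p+\kappa y^{-2}\partial_t. \tag{3.2}$$
Here $p=(\chi_{xx}+\kappa\chi_t)/y^2\chi$, computed in the original coordinates. Both $p$ and $y^{-2}$ are $O(w^{-2})$ at $p_\pm$.

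Equation (3.2) has a unique solution in powers of $\hbar$ with any prescribed value $\varphi$ at $p_+$. Its coefficients are holomorphic at $p_\pm$. Let $T_\beta\varphi$ be its value at $p_-$ after continuation back along $\beta$. With $\delta=\delta(\beta)$, the first order gives
$$T_\beta=1+\hbar\big(\kappa c_\delta\partial_t+\text{a function}\big)+O(\hbar^2),\qquad c_\delta=-\tfrac12\int_\beta\frac{dx}y=-\tfrac12\partial_uZ_\delta. \tag{3.3}$$

The *boundary value* of $\psi$ at $p_\pm$ is the coefficient of $e^{\kappa t/16}y^\mu e^{\mp2r/\epsilon_1}$, with $\log y$ continued along the path. The Voros operator $\widehat W_\beta$ sends the boundary value at $p_+$ to the one at $p_-$. Thus
$$\widehat W_\beta\big(e^{F_0/\epsilon_1\epsilon_2}\varphi\big)=e^{F_0/\epsilon_1\epsilon_2+Z_\delta/2\epsilon_1}\,n_\beta(z)\,T_\beta\varphi, \tag{3.4}$$
where $n_\beta$ is holomorphic and nonzero. Neither (3.1) nor the limiting normalization involves $a$. Hence continuation and boundary values commute with the operators $X_\gamma$.

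### 3.2. The degenerate conformal block

Put $a'=a+\epsilon_2/2$. Let $\Phi(\xi):V(a)\to V(a')$ be the primary field of weight $h=-\frac12-\frac34\kappa$. It satisfies $(L_{-1}^2+\kappa L_{-2})\Phi=0$ [BPZ].

Take its matrix element between the Whittaker vectors $\sum m_1^nv_n$ of $V(a')$ and $\sum m_2^nv_n$ of $V(a)$, where $\xi_1=-\epsilon_1\epsilon_2m_1\xi$ and $\xi_2=-\epsilon_1\epsilon_2m_2/\xi$. Removing the leading power of $\xi$ leaves a series $G\in\mathbb C[[\xi_1,\xi_2]]$ with constant term $1$. With $\theta_i=\xi_i\partial_{\xi_i}$, the null vector equation is
$$\big[\epsilon_1^2(\theta_1-\theta_2)^2-2a\epsilon_1\theta_1+2a'\epsilon_1\theta_2-\xi_1-\xi_2\big]G=0. \tag{3.5}$$
Equivalently, with $\bar a=a+\epsilon_2/4$, the series
$$\psi_a=e^{-\bar ax/\epsilon_1-\bar a^2t/\epsilon_1\epsilon_2}G$$
solves (3.1). Since (3.5) determines $G$, we have $\psi_a(x)=\psi_{-a'}(-x)$.

**Lemma 3.1.** *Let $a\ne0$ be real. Use the sheet on which $y$ has the sign of $a$ along the real axis, and normalize boundary values with $|y|^\mu$. Put*
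$$C(a)=\frac1{\sqrt2\,\Gamma_1(2a)}\quad(a>0),\qquad C(a)=\frac{\Gamma_1(\epsilon_1-2a)}{\sqrt2}\quad(a<0).$$
*Then the $F_g$ converge for small $\Lambda$. The WKB solution with boundary value $C(a)\mathcal Z^\circ(a)$ at $p_+$ has the expansion $\psi_a$ in powers of $\xi_1,\xi_2$.*

*Proof.* Write $\langle v\rangle$ for the matrix element with the right-hand vector replaced by $v$. The Ward identities are
$$\langle L_{-n}v\rangle=\big(m_1\delta_{n1}-\xi^{1-n}\partial_\xi-(1-n)h\xi^{-n}\big)\langle v\rangle,\qquad n\ge1. \tag{3.6}$$
Hence $G=\sum_n\Lambda^{4n}\mathcal D_nG_0$, where
$$G_0={}_0F_1(;1-\nu;\xi_1/\epsilon_1^2),\qquad \nu=2a/\epsilon_1.$$
Each $\mathcal D_n$ is a differential operator in $\xi_1$ with Laurent polynomial coefficients, which lowers the degree by at most $n$.

The ratio $G_0'/G_0$ is not rational. Reducing (3.5) modulo the Bessel operator therefore shows that $\sum\Lambda^{4n}\mathcal D_nK$ solves (3.5) for *every* solution $K$ of the Bessel equation of $G_0$.

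Put $s=\sqrt{\xi_1}/\epsilon_1$. Take for $K$ the Debye expansion of $2s^\nu K_\nu(2s)/\Gamma(\nu)$ if $a>0$, and of $\Gamma(1-\nu)s^\nu I_{-\nu}(2s)$ if $a<0$. These expansions are uniform on $0<\xi_1<\infty$ [DLMF, §10.41]. At $\xi_1=0$ they reproduce the Taylor series $G_0$. At infinity they give the constant $C(a)$.

On such a WKB series, every term of (3.6) except $m_1\delta_{n1}$ lowers the leading power of $r$ at infinity. So applying $\sum\Lambda^{4n}\mathcal D_n$ multiplies the boundary value by
$$\sum_n(m_1m_2)^n\langle v_n,v_n\rangle=\mathcal Z_{\rm inst}(a).$$
A WKB solution is determined, order by order in $\Lambda^4$ and $\hbar$, by its boundary value. Thus the solution in the statement is $\sum\Lambda^{4n}\mathcal D_nK$ times the prefactor of $\psi_a$.

In particular, its monodromy around $\gamma_A$ is $e^{-2\pi i\bar a/\epsilon_1}$. Compute this monodromy from (3.2) on a fixed small circle $|\xi_1|=\text{const}$. All coefficients are then holomorphic at $\Lambda^4=0$. Write $e^{F_1}f=\sum\varphi_k\hbar^k$. As in (3.3), since $\oint_{\gamma_A}dx/y\ne0$, order $\hbar^{k+1}$ gives
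$$\partial_t\varphi_k=\eta\,\varphi_k+\big(\text{differential operators applied to }\varphi_0,\dots,\varphi_{k-1}\big).$$
This equation is regular singular at $\Lambda^4=0$. By induction, the $\varphi_k$ converge on a common disc.

After removal of the prefactor, the WKB coefficients are single-valued in $\xi_1$. Their terms of order $\Lambda^{4n}$ have poles of order at most $n$ at $\xi_1=0$. They are therefore holomorphic in $(\xi_1,\xi_2)$, and the expansion is $\psi_a$. ∎

### 3.3. The difference equations

**Theorem 3.2.** *The $F_g$ extend holomorphically to $M$. For every arc $\beta$,*
$$\widehat W_\beta\mathcal Z=X_{-\delta(\beta)/2}\,\mathcal Z. \tag{3.7}$$
*The same holds with $\epsilon_1$ and $\epsilon_2$ exchanged.*

*Proof.* Take $a>0$. Apply Lemma 3.1 at $p_+$, and also at $p_-$ by means of $\psi_a(x)=\psi_{-a'}(-x)$. The two WKB solutions have the same expansion in $\xi_1,\xi_2$. Taking logarithms shows that they coincide. Hence
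$$\widehat W_{\beta_0}\mathcal Z^\circ(a)=\Gamma_1(2a)\Gamma_1(2a+\epsilon_+)\,\mathcal Z^\circ(a').$$
This says $\widehat W_{\beta_0}\mathcal Z(a)=\mathcal Z(a')$, which is (3.7) for $\beta_0$.

Continuation along $t\to t+2\pi i$ gives $\widehat W_{\beta_1}\mathcal Z(a)=e^{-2\pi i\bar a/\epsilon_1}\mathcal Z(a')$, which is (3.7) for $\beta_1$. Replacing $\hbar$ by $-\hbar$ gives (3.7) for $\iota\beta_0$ and $\iota\beta_1$.

For $\gamma\in\Gamma$, define the vector field
$$\mathsf v_\gamma=\tfrac12\big(\langle\gamma,\gamma_A\rangle\partial_a+\partial_uZ_\gamma\,\partial_t\big). \tag{3.8}$$
Since $\partial_ua\ne0$, a basis of $\Gamma$ gives a frame. By (2.1) and (3.3), the equations for $\beta_0,\beta_1$ express $d\varphi_k$ linearly through $\varphi_k$ and derivatives of $\varphi_0,\dots,\varphi_{k-1}$. The coefficients are holomorphic on $M$. So the $\varphi_k$ and the four identities extend to $M$, and $\varphi_0$ stays nonzero.

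It remains to treat a general arc. The four arcs above lift to a square grid in the universal cover of $\Sigma$. Its vertices lie over $p_\pm$, and each square has a turning point at its centre. At each vertex take the WKB solution with boundary value $\mathcal Z$. We have shown that continuation along an edge with displacement $e$ acts on these solutions by $X_e$.

Every arc is isotopic to a straight segment. Retract it onto the grid, away from the centres. The segment is symmetric about its midpoint, so we get a palindromic word $e_1\cdots e_n$. For such a word $\sum_{i<j}\langle e_i,e_j\rangle=0$, and hence $X_{e_1}\cdots X_{e_n}=X_{e_1+\dots+e_n}$. This proves (3.7). The last assertion follows from the symmetry of $\mathcal Z$. ∎

## 4. Borel transform of the partition function

Fix $z_0\in M$ and a non-BPS direction $\vartheta$. Until §5.4 we assume
$$\inf_{n\ge1}\,n\cdot\operatorname{dist}(n\kappa,\mathbb Z)>0. \tag{4.1}$$
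This holds for non-real $\kappa$ and for real quadratic irrationals. All estimates will be locally uniform in $\kappa$ as long as the infimum is bounded below.

### 4.1. Tame operators

Let $B_\rho$ be the ball of radius $\rho\le\rho_0$ about $z_0$, with $\rho_0$ small. We work in two settings at once.

**(A)** The parameter $\hbar$ is a small number on a fixed ray with $|\arg\hbar-\vartheta|<\pi/2$. We put $\sigma=1/|\hbar|$, and $\|\cdot\|_\rho$ is the supremum on $B_\rho$.

**(B)** The parameter $\hbar$ is formal, $\sigma$ is any large number, and $\mathcal K$ is a thin convex neighbourhood of $[0,Le^{i\vartheta}]$. For series whose Borel transform is holomorphic on $B_\rho\times\mathcal K$, we put
$$\|\varphi\|_\rho=\sup_{B_\rho}|\varphi_0|+\int_0^\infty e^{-\sigma s}\sup_{z\in B_\rho,\ \zeta\in\mathcal K,\ |\zeta|=s}|\hat\varphi|\;ds.$$

Both norms are submultiplicative, obey Cauchy's estimates, and satisfy $\|\hbar\|\le1/\sigma$. An operator $P$ commuting with $\hbar$ is *tame* if
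$$\|P\varphi\|_\rho\le C\|\varphi\|_{\rho+C/\sigma}$$
whenever $\sigma$ is large and $\rho+C/\sigma\le\rho_0$. In (B) we also require $P=\sum\hbar^kP_k$, where the $P_k$ are differential operators and $P_0$ is a function.

Tame operators form an algebra. It contains the holomorphic functions of $(z,\hbar)$, the operators $\hbar\partial_a$ and $\hbar\partial_t$, and the shifts
$$\tau_{\mathsf v}\varphi(z)=\varphi(z+\hbar\mathsf v(z)).$$
Write $P\equiv Q$ if $P-Q$ is $\hbar$ times a tame operator. Taylor's formula shows that $\tau_{\mathsf v}\tau_{\mathsf v'}\equiv\tau_{\mathsf v+\mathsf v'}$, and that shifts commute with functions modulo $\equiv$.

### 4.2. Voros operators along a strip

**Lemma 4.1.** *Let $\beta$ be a trajectory of phase $\vartheta$ in a strip, and let $\delta=\delta(\beta)$. In both settings $T_\beta$ is defined and tame, and*
$$T_\beta\equiv\tau_{\kappa c_\delta\partial_t}.$$
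*If $\hat\varphi$ is holomorphic along the ray of direction $\vartheta$, then $T_\beta\mathcal S_\vartheta\varphi\approx\mathcal S_\vartheta T_\beta\varphi$.*

*Proof.* For $z\in B_{\rho_0}$, the coefficients of $D$ are holomorphic on a fixed strip of direction $\vartheta$ in the $w$-plane. They are $O((1+|w|)^{-2})$ there. Equation (3.2) with $g(+\infty)=\varphi$ becomes
$$g=\varphi+J\mathcal GDg,\qquad Jh=-\int_w^\infty h,\qquad \mathcal G=\hbar(2-\hbar\partial_w)^{-1}. \tag{4.2}$$
In (A) and (B) respectively, $\mathcal G$ is given by
$$\mathcal Gh=\int_w^\infty e^{-2(w'-w)/\hbar}h(w')\,dw',$$
$$\widehat{\mathcal Gh}=\tfrac12h_0\big(w+\tfrac\zeta2\big)+\tfrac12\int_0^\zeta\hat h\big(w+\tfrac{\zeta-\zeta'}2,\zeta'\big)\,d\zeta'.$$
In (B) we use the pairs $(w,\zeta)$ for which both $w$ and $w+\zeta/2$ lie in the strip. The last formula preserves this set and the value of $w+\zeta/2$.

Let $s=\operatorname{Re}e^{-i\vartheta}w$ in (A), and $s=\operatorname{Re}e^{-i\vartheta}(w+\zeta/2)$ in (B). Let $\|\cdot\|_{\rho,s}$ include the supremum over the points with given $s$. In (A) the kernel of $J\mathcal G$ is bounded by $|\hbar|$. In (B) the operator $\mathcal G$ has norm at most $1/\sigma$. So in both cases
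$$\|J\mathcal GDh\|_{\rho,s}\le\frac C{\sigma\eta}\int_s^\infty\frac{\|h\|_{\rho+\eta,s'}}{1+s'^2}\,ds'. \tag{4.3}$$

Apply this $n$ times with $\eta/n$ in place of $\eta$. Then $(J\mathcal GD)^n$ has norm at most $(C\pi n/\sigma\eta)^n/n!$, with total loss of radius $\eta$. The Neumann series for (4.2) therefore converges with $\eta=C'/\sigma$. Hence $T_\beta\varphi=g(-\infty)$ is tame.

Now put $c=J(y^{-2}/2)$ and $g^0=\varphi(a,t+\kappa\hbar c)$. Since $\mathcal G=\frac\hbar2(1+\mathcal G\partial_w)$,
$$\varphi+J\mathcal GDg^0-g^0=\tfrac\hbar2J\big(pg^0+\kappa^2\hbar\,c_ty^{-2}\varphi_t\big)+\tfrac\hbar2J\mathcal G\,\partial_wDg^0,$$
where $\varphi_t$ is evaluated at the shifted point. The right side is $\hbar$ times a tame expression in $\varphi$, uniformly in $w$. Indeed, $\partial_wDg^0$ costs one factor of $\sigma$, and $J\mathcal G$ gains one. Applying the Neumann series and letting $w\to-\infty$ proves the congruence.

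Finally, the truncated Laplace transform of a convolution differs from the product of the truncated transforms by an integral over total length greater than $L$. So $\mathcal S_\vartheta g$ solves (4.2) in setting (A) up to $O(e^{-c'L/|\hbar|})$, with $c'>0$ independent of $L$. The bound on the Neumann series gives the last claim. ∎

The last argument, applied to Taylor series, also shows that $\mathcal S_\vartheta$ commutes up to $\approx$ with shifts and with multiplication by convergent series.

### 4.3. Reduction to a differential equation

There are two strips of phase $\vartheta$. For each, remove the nonzero prefactors from (3.7) and apply $\tau_{-\kappa c_\delta\partial_t}$. Order $\hbar^0$ of (3.7) gives $n_\beta=m_{-\delta/2}(z,0)$. By (2.1), (3.4) and Lemma 4.1, we obtain equations
$$\mathcal E_if=0,\qquad \mathcal E_i\equiv\tau_{\kappa\mathsf v_{\delta_i}}-1\qquad(i=1,2).$$
The two strips of phase $\vartheta+\arg\kappa$, with $\epsilon_1$ and $\epsilon_2$ exchanged, give
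$$\mathcal E_if=0,\qquad \mathcal E_i\equiv\tau_{\mathsf v_{\delta_i}}-1\qquad(i=3,4).$$
Each pair $(\delta_1,\delta_2)$ and $(\delta_3,\delta_4)$ is a basis of $\Gamma$.

**Lemma 4.2.** *In both settings there are tame operators $P,Q_i$, with values in one-forms on $B_{\rho_0}$, such that*
$$\hbar(d-P)=\sum_{i=1}^4Q_i\mathcal E_i. \tag{4.4}$$

*Proof.* We first find entire functions $A,B$ of exponential type with
$$A(\lambda)(e^{\kappa\lambda}-1)+B(\lambda)(e^\lambda-1)=\lambda. \tag{4.5}$$
Put $\lambda_n=2\pi in$. By (4.1), $\lambda_n/(e^{\kappa\lambda_n}-1)=O(n^2)$. Hence
$$A(\lambda)=\sum_{n\ne0}\frac{\lambda_n}{e^{\kappa\lambda_n}-1}\Big(\frac\lambda{\lambda_n}\Big)^4\,\frac{e^\lambda-1}{\lambda-\lambda_n}$$
is entire of exponential type. The function $\lambda-A(\lambda)(e^{\kappa\lambda}-1)$ vanishes on $2\pi i\mathbb Z$, so (4.5) defines an entire $B$ of exponential type.

Write $A(\lambda)=\oint A^*(s)e^{s\lambda}ds$, integrating over a large circle, and put $A[\mathsf v]=\oint A^*(s)\tau_{s\mathsf v}\,ds$. Define $B[\mathsf v]$ in the same way. Apply (4.5), with $\lambda=\partial_s$, to the function $s\mapsto\varphi(z+\hbar s\mathsf v(z))$. This gives
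$$A[\mathsf v](\tau_{\kappa\mathsf v}-1)+B[\mathsf v](\tau_{\mathsf v}-1)\equiv\hbar\mathsf v.$$

Modulo $\equiv$, the left ideal generated by the $\mathcal E_i$ contains $\tau_{\kappa\mathsf v_\gamma}-1$ and $\tau_{\mathsf v_\gamma}-1$ for every $\gamma\in\Gamma$. It therefore contains $\hbar\mathsf v_\gamma$. These vector fields span the tangent space, which proves (4.4). ∎

Let $I\varphi(z)=\int_{z_0}^zP\varphi$, integrated along the straight segment. Induction on $n$ gives
$$\|I^n\varphi\|_\rho\le\frac{C^n(\rho+nC/\sigma)^n}{n!}\,\|\varphi\|_{\rho+nC/\sigma}. \tag{4.6}$$

### 4.4. Proof of Theorem 1.2(1) under (4.1)

The series $h=f/f(z_0)$ satisfies $h=1+Ih$ by (4.4). This equation has only one formal solution. Indeed, the lowest coefficient of the difference of two solutions satisfies a homogeneous linear ODE along rays, with zero initial value.

For large $n$, use (4.6) in setting (B) with $\sigma=2Cn/\rho_0$. It gives
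$$\|I^n1\|_{\rho_0/2}\le(C\rho_0)^n/n!.$$
Removing the weight $e^{-\sigma|\zeta|}$ on the bounded set $\mathcal K$ costs only $e^{O(n)}$. So the Borel transforms of $\sum I^n1$ converge locally uniformly on $B_{\rho_0/2}\times\mathcal K$. Their sum is $\hat h$.

Homogeneity gives
$$\hbar\partial_\hbar\log f(z_0)=-\big((a\partial_a+4\partial_t)h\big)(z_0).$$
Inverting $\hbar\partial_\hbar$, exponentiating and multiplying all preserve holomorphy of Borel transforms on the convex set $\mathcal K$. Hence $\hat f$ is holomorphic on $B_{\rho_0/2}\times\mathcal K$. The length $L$ was arbitrary. ∎

## 5. Stokes phenomenon and resurgence

### 5.1. Exact Voros operators

Now let $\hbar$ be a small number on a fixed ray, with a chosen logarithm. Call an operator *moderate* if, after conjugation by $e^{F_0/\epsilon_1\epsilon_2}$, it has norm $O(e^{C/|\hbar|})$ from a ball to any smaller ball. Moderate operators preserve $\approx$.

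Consider the Picard series for (3.1) with Cauchy data at a fixed $x$. Over a bounded distance, with loss of radius $\eta$, its $n$th term is bounded by $(C|\hbar|^{-2}+Cn/\eta)^n/(2n)!$. So solutions are entire in $x$, and continuation over bounded distances is moderate.

Put
$$R_j=\exp\big(t/4+x/2-\pi ij-\log\epsilon_1\big),$$
with the evident logarithm. Near $\operatorname{Re}x=+\infty$, solve (4.2) along half-lines on which $\operatorname{Re}(w/\hbar)$ does not decrease. Estimate (4.3) applies on these half-lines. For any boundary value $b(t)$ it gives a solution
$$\Psi_j[b]\sim e^{\kappa t/16}R_j^\mu e^{-2R_j}\,b,\qquad|\arg R_j|<3\pi/2.$$

In the direction $\arg R_j=\pi/2$ we may take $w/\hbar$ imaginary, so both $e^{\pm w/\hbar}$ are bounded. Variation of constants in (3.2) then gives a Volterra system with the bound (4.3), solvable from either end of the half-line. Thus every solution is uniquely of the form $\Psi_j[b]+\Psi_{j+1}[b']$, with $b,b'$ depending moderately on the Cauchy data.

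Let $D_j\psi$ be the coefficient of $e^{\kappa t/16}R_j^\mu e^{2R_j}$ in $\psi$, for $|\arg R_j|<\pi/2$. Put $\varpi=e^{\pi i\mu}$, so that $\varpi^2=-q^{-1}$. Then $D_j\Psi_j=0$ and $D_{j\pm1}\Psi_j=\varpi^{\pm1}$. Therefore
$$\psi=\Psi_j[\varpi^{-1}D_{j+1}\psi]+\Psi_{j+1}[\varpi D_j\psi]. \tag{5.1}$$

Let $R'_k,\Psi'_k,D'_k$ be the images of $R_{-k},\Psi_{-k},D_{-k}$ under $x\mapsto-x$. The symmetries $x\mapsto x+2\pi i$ and $x\mapsto-x$ show that
$$D'_k\Psi_j=D_j\Psi'_k=:W_{k-j}.$$
They also show that $\mathsf L=\varpi D'_{k+1}\Psi'_{k-1}$ is independent of $k$. These operators are moderate and commute with all $X_\gamma$ and $\widetilde X_\gamma$.

**Proposition 5.1.** *For all $n$,*
$$W_{n+1}W_{n-1}=1+q^{-1}W_n^2, \tag{5.2}$$
$$W_{n+1}+qW_{n-1}=\mathsf LW_n. \tag{5.3}$$

*Proof.* Apply (5.1) with $j=0$ to $\Psi'_n[b]$, and then apply $D'_{n+1}$. The result is
$$\varpi^{-1}=\varpi^{-1}W_{n+1}W_{n-1}+\varpi W_n^2,$$
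which is (5.2).

The reflection of (5.1) is $\psi=\Psi'_n[\varpi^{-1}D'_{n-1}\psi]+\Psi'_{n-1}[\varpi D'_n\psi]$. Taking $\psi=\Psi_0[b]$ and applying $D'_{n+1}$ gives (5.3). ∎

### 5.2. Action on the partition function

Let $\vartheta\in\mathbb R$ be saddle-free, with $|\arg\hbar-\vartheta|<\pi/2$. Lift a trajectory in a strip to the $x$-plane. There are unique $j,k$ such that $\arg R_j$ and $\arg R'_k$ tend to $\vartheta-\arg\hbar$ at its two ends. Label the strip by $n=k-j$. The label does not depend on $\hbar$, so it is defined for every saddle-free $\vartheta\in\mathbb R$.

The lifted trajectory is simple and has horizontal ends, so its total turning is zero. Since $\arg(y\,dx)$ is constant along it, the branch of $\log(y/\epsilon_1)$ asymptotic to $\log R_j$ continues to the branch asymptotic to $\log R'_k$. Hence $W_n$ is exactly the operator (3.4) in setting (A).

The two strips have consecutive labels $n,n+1$. Write $\delta_n,\delta_{n+1}$ for their cycles. All these triangulations are related by orientation-preserving homeomorphisms, so comparison with $\beta_0,\beta_1$ gives $\langle\delta_n,\delta_{n+1}\rangle=-2$.

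Put $A_n^\vartheta=X_{-\delta_n/2}$ and $A^\vartheta_{n+1}=X_{-\delta_{n+1}/2}$. Extend this pair to a sequence in the skew field of the quantum torus by
$$A_{k-1}A_{k+1}=1+q^{-1}A_k^2. \tag{5.4}$$
By induction, $A_kA_{k+1}=q^{-1}A_{k+1}A_k$ for all $k$.

Let $N_k=A_k^{-1}(A_{k+1}+qA_{k-1})$. Substitution of (5.4) shows that both $N_k$ and $N_{k+1}$ equal
$$A_k^{-1}A_{k+1}+A_kA_{k+1}^{-1}+qA_k^{-1}A_{k+1}^{-1}.$$
So $N_k$ is a Laurent polynomial $\mathsf N$ independent of $k$. It follows that every $A_k$ is a Laurent polynomial.

**Lemma 5.2.** *If $\vartheta$ is non-BPS, then $W_k\mathcal S_\vartheta\mathcal Z\approx A_k^\vartheta\mathcal S_\vartheta\mathcal Z$ for every $k$.*

*Proof.* Write $Y=\mathcal S_\vartheta\mathcal Z$. For $k=n,n+1$ the claim follows from Theorem 3.2 and Lemma 4.1. The $W$'s commute with the $A$'s, so (5.2) gives
$$W_{n+2}Y\approx A_n^{-1}W_{n+2}W_nY\approx A_{n+2}Y.$$
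Then (5.3) gives $\mathsf LY\approx\mathsf NY$. Using (5.3) upward and downward proves the claim for all $k$. ∎

**Lemma 5.3.** *For $\Delta$ as in Theorem 1.2(2), we have $U(\Delta)A_k^{\vartheta_-}=A_k^{\vartheta_+}U(\Delta)$ for every $k$.*

*Proof.* By (5.4), it suffices to check two consecutive values of $k$.

Suppose first that $\Delta$ contains the phase of a single saddle connection, of class $\gamma$. One strip persists, with label $n$, say. Its trajectories are disjoint from the saddle connection, so $\delta_n=\pm\gamma$. Thus $A_n$ is unchanged and commutes with $U_\gamma$.

The other strip, with cycle $\delta$, is replaced by one with label $k=n\pm1$ and cycle $\delta'$. Relation (5.4) gives
$$A_k^{\vartheta_-}=X_{\delta/2}+X_{\delta/2-\delta_n}=X_\nu+X_{\nu+\gamma}$$
for a unique $\nu$. Since $\operatorname{Re}(Z_\gamma/\hbar)>0$, Lemma 5.2 shows that $W_k\mathcal S_{\vartheta_-}\mathcal Z/\mathcal S_{\vartheta_-}\mathcal Z$ has exact order $e^{-Z_\nu/\hbar}$. Lemma 4.1, applied in the new strip, shows that it has exact order $e^{Z_{\delta'}/2\hbar}$. This holds for all $z$ near $z_0$. Hence $\nu=-\delta'/2$ and $A_k^{\vartheta_+}=X_\nu$.

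The new trajectory crosses the saddle connection once on each sheet and has the larger phase. So $\langle\gamma,\delta'\rangle=2$ and $\langle\gamma,\nu\rangle=-1$. Therefore
$$E(X_\gamma)(X_\nu+X_{\nu+\gamma})=E(X_\gamma)(1+qX_\gamma)X_\nu=E(q^2X_\gamma)X_\nu=X_\nu E(X_\gamma).$$
This proves the lemma for any finite number of flips.

The remaining case is that $\Delta$ contains the phase of the ring domain, or a common phase of $\gamma_1$ and $\gamma_2$. Consider the whole half-plane from $\vartheta_-$ to $\vartheta_-+\pi$. By (2.2), its factor is $U_{\gamma_1}U_{\gamma_2}$.

By Proposition 2.1(2), we can move the periods until $\arg Z_{\gamma_2}<\arg Z_{\gamma_1}$ without changing $A^{\vartheta_-}$ or $A^{\vartheta_-+\pi}$. There the half-plane contains two flips. So $U_{\gamma_1}U_{\gamma_2}$ intertwines these two sequences.

At the original point, the sector from $\vartheta_+$ to $\vartheta_-+\pi$ contains finitely many flips. Cancelling their factors proves the lemma. ∎

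### 5.3. Proof of Theorem 1.2(2) under (4.1)

Put $Y=\mathbb S(\Delta)\mathcal S_{\vartheta_-}\mathcal Z$. The operator $\widetilde U(\Delta)$ commutes with the $A_k$. So Lemmas 5.2 and 5.3 give
$$W_kY\approx\mathbb S(\Delta)A_k^{\vartheta_-}\mathcal S_{\vartheta_-}\mathcal Z\approx A_k^{\vartheta_+}Y.$$
The same holds with $\epsilon_1$ and $\epsilon_2$ exchanged.

Let $f^{(1)}$ and $f^{(2)}$ be $\mathcal S_{\vartheta_+}\mathcal Z$ and $Y$ divided by $e^{F_0/\epsilon_1\epsilon_2+F_1}$. Both tend to $1$ as $\hbar\to0$. Both satisfy $\mathcal E_if^{(j)}\approx0$ for the four operators of the direction $\vartheta_+$.

Put $c(\hbar)=f^{(1)}(z_0)/f^{(2)}(z_0)$ and $e=f^{(1)}-cf^{(2)}$. Then $e(z_0)=0$, and (4.4) gives $e\approx Ie$. Iterate this relation $n=\lfloor\rho_0/(2C|\hbar|)\rfloor$ times, decreasing $\rho_0$ first if necessary. By (4.6), the errors add up to a bounded multiple of the first error. The remainder is $O((C\rho_0)^n/n!)$, which is smaller than every $e^{-N/|\hbar|}$. Hence $e\approx0$.

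Both $f^{(j)}$ are invariant, up to $\approx$, under rescaling $(a,\Lambda,\hbar)$ by a fixed real $\lambda<1$ close to $1$. Thus $c(\lambda\hbar)\approx c(\hbar)$. Sum this relation over the points $\lambda^j\hbar$ and use $c\to1$. We get $c\approx1$, which proves (1.2). ∎

### 5.4. Removing the condition on $\kappa$

Let $\kappa_0\ne0$ be real. Choose real quadratic irrationals close to $\kappa_0$ on either side, and take the circle having the interval between them as a diameter. The distance from a real number to this circle is attained at one of these two points. So (4.1) holds uniformly on the circle.

If the circle is small, the given non-BPS directions remain non-BPS and their strips persist. The bounds of §4.4 are then uniform on the circle. The coefficients of $f$ are holomorphic in $\kappa$, so Cauchy's formula in $\kappa$ proves part (1) at $\kappa_0$.

For part (2), fix $L$ and keep the monomials of $\mathbb S(\Delta)$ whose exponents at $(z_0,\kappa_0)$ have modulus at most $L$. Terms whose poles cancel at $\kappa_0$ have the same exponent there, so they are kept together. Inside a sufficiently small circle, the truncated difference in (1.2) is therefore holomorphic in $\kappa$.

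On the circle, §5.3 bounds this difference by $O(e^{-(c'L-C)/|\hbar|})$ after removal of $e^{F_0/\epsilon_1\epsilon_2}$. The constants $c'>0$ and $C$ do not depend on the circle. The maximum principle proves part (2) at $\kappa_0$.

### 5.5. Endless continuation

Let $\mathcal F$ be the space of finite sums of series
$$m(z,\hbar)\,(\partial_a^jf)(a+c\hbar,t),$$
where $m$ is holomorphic in $z$ and meromorphic at $\hbar=0$. Part (1) of Theorem 1.2 holds for every $\varphi\in\mathcal F$. Applying these operations to (1.2) and using (2.1), we get
$$\mathcal S_{\vartheta_+}\varphi-\mathcal S_{\vartheta_-}\varphi\approx\sum_\omega e^{-\omega/\hbar}\mathcal S_{\vartheta_-}\varphi_\omega,\qquad\varphi_\omega\in\mathcal F.$$

Let $\mathcal P$ be the set of nonzero exponents occurring in the factors of single rays. By Proposition 2.1, it is finite in every disc. For $\lambda>0$, let $\mathcal P_\lambda$ be the finite set of sums $\omega_1+\dots+\omega_k$ with $k\ge0$, $\omega_i\in\mathcal P$ and $\sum|\omega_i|<\lambda$.

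**Theorem 5.4.** *For $\varphi\in\mathcal F$, the germ $\hat\varphi$ continues along every path of length less than $\lambda$ that avoids $\mathcal P_\lambda$ after leaving $0$.*

*Suppose $\kappa$ is not rational, and approach $\omega\in\mathcal P$ along the counterclockwise side of its ray. Let $e^{F_0/\epsilon_1\epsilon_2+F_1-\omega/\hbar}f_\omega$ be the term of exponent $\omega$ obtained by applying the factor of that ray to $\mathcal Z$. Then*
$$\hat f(\zeta)=-\frac1{2\pi i}\Big(\frac{f_\omega|_{\hbar=0}}{\zeta-\omega}+\hat f_\omega(\zeta-\omega)\log(\zeta-\omega)\Big)+\text{holomorphic}. \tag{5.5}$$
*For rational $\kappa$, the finitely many negative powers of $\hbar$ in $f_\omega$ add poles of higher order.*

*Proof.* Fix a direction $\vartheta$ and a number $N$. Choose non-BPS directions $\vartheta_\pm$ on either side, so close that every exponent in $\Delta$ of modulus at most $2N$ has phase $\vartheta$. Take $\arg\hbar=\vartheta$ and $L$ large.

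Form a compactly supported distribution $\varrho$ as follows. Take $\hat\varphi\,d\zeta$ on $[0,Le^{i\vartheta_+}]$, and subtract $\hat\varphi\,d\zeta$ on $[0,Le^{i\vartheta_-}]$. For each $\omega$ with $|\omega|\le2N$, subtract $\hat\varphi_\omega(\zeta-\omega)\,d\zeta$ on the cut $\omega+[0,Le^{i\vartheta_-}]$. Also subtract the delta function at $\omega$ and its derivatives, with the coefficients given by the non-positive powers of $\hbar$ in $\varphi_\omega$.

The Laplace transform $\mathcal L\varrho(s)$ is $O(e^{-N|s|})$ along $\arg s=-\vartheta$. For $\operatorname{Re}(e^{-i\vartheta}\zeta)<0$,
$$\int\frac{\varrho(d\zeta')}{\zeta'-\zeta}=\int_0^{\infty e^{-i\vartheta}}e^{\zeta s}\mathcal L\varrho(s)\,ds.$$
The right side is holomorphic for $\operatorname{Re}(e^{-i\vartheta}\zeta)<N$.

Apply the Plemelj formula on both boundary rays of $\Delta$. It shows that $\hat\varphi$ extends to this part of $\Delta$, minus the cuts. There it equals a holomorphic function plus the Cauchy transforms of the distributions attached to the $\omega$. This gives (5.5). It also shows that the jump across the cut from $\omega$ is $\hat\varphi_\omega(\zeta-\omega)$.

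The BPS directions form a compact countable set, so finitely many disjoint sectors of this kind cover them. We obtain a branch of $\hat\varphi$ on the disc $|\zeta|<\lambda$ minus finitely many cuts.

Continue along a path, which we may take to cross the cuts transversally. Each crossing at a point $\zeta$ adds a term $\pm\hat\varphi_\omega(\zeta-\omega)$. If the sectors are narrow, the length already travelled is at least $|\omega|+|\zeta-\omega|-\eta$, with $\eta$ as small as we wish. So the new term only has to be continued along a path of length less than $\lambda-|\omega|$. After a small perturbation of its initial segment, that path avoids $\mathcal P_{\lambda-|\omega|}$.

Since $|\omega|$ is bounded below on $\mathcal P$, induction on $\lambda$ proves the theorem. ∎

This completes the proof of Theorem 1.2.

**Remark 5.5.** Let $\kappa>0$ be irrational. Let $\gamma$ be the class of a saddle connection that is alone on its ray and has $\langle\gamma,\gamma_A\rangle\ne0$. The $k$th Taylor coefficient of $E$ has modulus $\prod_{j\le k}|q^j-q^{-j}|^{-1}\ge2^{-k}$. By (2.1) and (5.5), the residue of $\hat f$ at $kZ_\gamma$ has modulus at least
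$$\frac{2^{-k}}{2\pi}\exp\Big(\tfrac12\kappa k^2\langle\gamma,\gamma_A\rangle^2\operatorname{Re}\partial_a^2F_0\Big).$$
Riemann's bilinear relation gives $\operatorname{Re}\partial_a^2F_0>0$. So these residues grow faster than any exponential.
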